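\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The left tail of the maximum of the zeta-function]{On the left tail of the maximum of the Riemann zeta-function in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Riemann hypothesis, we determine the exponent of the left tail in the Fyodorov--Hiary--Keating problem. The maximum of $\log|\zeta|$ on a random interval of length $2h$ of the critical line falls short of its typical size by $y$ with probability $\exp(-y^{\alpha+o(1)})$, where $\alpha=\pi/\arcsin(1/\cosh\pi h)$. This holds from bounded $y$ up to $(\log T)^{1/\alpha-\epsilon}$, and also for $\pm\Im\log\zeta$. The exponent comes from a harmonic measure in the critical strip and always exceeds the Gaussian exponent $2$. Results about intervals without a sign change of $S(t)$ follow.
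\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with large deviations of $\log\zeta(1/2+it)$ on whole intervals. Let $t$ be uniformly distributed on $[T,2T]$. By Selberg's theorem \cite{Se}, the real and imaginary parts of $\log\zeta(1/2+it)$ are asymptotically normal with variance $(\log\log T)/2$. The conjecture of Keating and Snaith \cite{KS} refines this to mod-Gaussian convergence, with a limiting function made of a random matrix factor and an arithmetic factor. Wahl \cite{W} proved mod-Gaussian convergence for a long sum over primes, where the arithmetic factor is a product of Bessel functions. Under the Riemann hypothesis (RH) he deduced a large deviation principle for $\pi S(t)=\Im\log\zeta(1/2+it)$. On the scale $\log\log T$, the upper tails of $\log|\zeta|$ and $\pm S$ are now known up to constants (see \cite{AC}, \cite{ABRo}, \cite{Hu}). In these results the small primes affect only the constants.

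Fyodorov, Hiary, and Keating \cite{FHK} extended the comparison with random matrices from points to intervals. They conjectured that, for fixed $h>0$,
\begin{equation}\label{eq:fhk}
 \max_{|v|\leq h}\log|\zeta(1/2+it+iv)|-m,\qquad m=\log\log T-\tfrac34\log\log\log T,
\end{equation}
has a limiting distribution. The leading order was established in \cite{Na} and \cite{ABBRS}, and an upper bound with the second term in \cite{H2}. Arguin, Bourgade, and Radziwi\l\l\ \cite{ABR1}, \cite{ABR2} proved, for $h=1$, that \eqref{eq:fhk} is tight and that its right tail has the predicted order $ye^{-2y}$. For the left tail they obtained the bound $O(y^{-c})$, with some $c>0$, when $y\leq(\log\log T)^{1/10}$ (see \cite[Theorem 1]{ABR2}). We know of no better bound in the literature, even under RH, and of no conjecture for the true order.

Our aim is to determine this tail. To treat the modulus and the argument together, fix $\theta\in[-\pi/2,\pi/2]$ and put
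\begin{equation*}
 \LL(t)=\Re\big(e^{-i\theta}\log\zeta(1/2+it)\big),\qquad M(t)=\sup_{|v|\leq h}\LL(t+v),
\end{equation*}
the ordinates of zeros being omitted. In Sections~\ref{upper} and~\ref{lower} we prove:

\begin{thm}\label{thma} Assume RH. Let $h>0$, $0<\epsilon<1$, and
\begin{equation}\label{eq:alpha}
 \alpha=\alpha(h)=\frac{\pi}{\arcsin(1/\cosh\pi h)}.
\end{equation}
There are positive constants $c$, $C$, $y_0$, and $T_0$, depending only on $h$, $\theta$, and $\epsilon$, such that for $T\geq T_0$ and $y_0\leq y\leq(\log T)^{(1-\epsilon)/\alpha}$
\begin{equation*}
 e^{-Cy^\alpha(\log y)^{4\alpha+4}}\leq\frac1T\operatorname{meas}\{t\in[T,2T]:M(t)\leq m-y\}\leq e^{-cy^\alpha(\log y)^{-2\alpha}}.
\end{equation*}
\end{thm}

The range of $y$ is nearly as long as one can ask for, since $e^{-y^\alpha}=1/T$ when $y=(\log T)^{1/\alpha}$. The function $\alpha(h)$ increases from $2$ to $\infty$, with $\alpha(1/2)=7.66\dots$ and $\alpha(1)=36.37\dots$. Letting $T\rightarrow\infty$ with $y$ fixed, we obtain:

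\begin{corollary}\label{cor1} Assume RH. If $F$ is the distribution function of a limit in law of \eqref{eq:fhk} along a sequence $T\rightarrow\infty$, then $F(-y)=\exp(-y^{\alpha+o(1)})$ as $y\rightarrow\infty$.
\end{corollary}

Thus the left tail, unlike the right tail, is not that of a Gaussian model. A Gaussian field whose Cameron--Martin space contains a function equal to $1$ on the interval can be lowered by $y$ at the cost $e^{-O(y^2)}$ (compare to \cite[Theorem 7]{Ni}). Saksman and Webb \cite{SW} showed that the logarithm of the random Euler product differs from a log-correlated Gaussian field only by a smooth function. For the left tail this difference is decisive.

The choice $y=m$ gives the frequency of intervals without a sign change of $S$.

\begin{corollary}\label{cor2} Assume RH. Let $H>0$. The proportion of $t\in[T,2T]$ such that $S$ does not change sign in $[t,t+H]$ is
\begin{equation*}
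 \exp\big(-(\log\log T)^{\alpha(H/2)+o(1)}\big)\qquad\text{as }T\rightarrow\infty.
\end{equation*}
The same holds for the proportion of $t$ such that $|\zeta(1/2+it')|\leq1$ for all $t'\in[t,t+H]$.
\end{corollary}

The largest admissible $y$ yields extreme values which persist on a whole interval.

\begin{corollary}\label{cor3} Assume RH. As $T\rightarrow\infty$, we have
\begin{equation*}
 (\log T)^{1/\alpha-o(1)}\leq-\inf_{T\leq t\leq2T}M(t)\leq(\log T)^{2/\alpha+o(1)}.
\end{equation*}
\end{corollary}

As $h\rightarrow0$, these exponents tend to $1/2$ and $1$, the exponents in the bounds of Montgomery \cite{Mo} and Littlewood for single values of $S(t)$. Lower bounds for the maximum on all intervals of slowly growing length were studied by Korolev \cite{Ko}.

We explain where \eqref{eq:alpha} comes from. To lower the maximum by $y$, the small primes must contribute about $-y$ throughout the interval. Each of them has bounded amplitude, so this requires a sum over the primes up to some $e^u$ with much cancellation inside the interval. Such a sum is essentially bounded on $\Re s=1$ and at most $e^{u/2}$ on the critical line. Now $2/\alpha$ is the harmonic measure at $1/2+it$ of the two half-lines $\{1/2+it+iv:|v|\geq h\}$ in the critical strip. The two-constants theorem therefore suggests that the attainable depth is $e^{u/\alpha}$. The cost of prescribing these primes is roughly $\exp(-e^u)$. Section~\ref{harm} makes this precise.

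It remains to show that the large primes behave typically on events as rare as these. Here we build on Bramson's barrier method \cite{B}, its implementation by Dirichlet polynomials in \cite{ABR1} and \cite{ABR2}, Harper's treatment of the largest primes \cite{H1}, and the resonance method \cite{So1}. To pass from polynomial to stretched exponential decay, we run many second moment arguments at once, using blocks of primes whose correlations decay very quickly.

We do not prove that \eqref{eq:fhk} converges in law, and we do not determine the power of $\log y$ in Theorem~\ref{thma}. A formally verified proof of RH was announced by Alp\"oge in November 2026 (see \cite{As}, \cite{Hu}). We keep RH as a hypothesis. Granting that proof, all our results are unconditional.

\begin{notation} We write $n=\log\log T$ and $\hat f(\xi)=\int f(v)e^{i\xi v}dv$. Normalized Lebesgue measure on $[T,2T]$ and its expectation are denoted by $\PP_T$ and $\E_T$. Constants may depend on $h$, $\theta$, and $\epsilon$, and $T$ and $y$ are always sufficiently large. The variables $\NN_1,\NN_2,\dots$ are independent Gaussians with expectation $0$ and variance $1/2$. Given a large integer $N$, we put
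\begin{equation*}
 \lambda=1-\frac{3\log N}{4N},\qquad \ell_j=2+\min(j,N-j).
\end{equation*}
RH is assumed from now on.
\end{notation}

\section{Mean values of sums over primes}\label{moments}
By a \emph{polynomial of length at most $x$} we mean a linear combination $\Psi$ of the functions $(a/b)^{it}$ with integers $1\leq a,b\leq x$. We write $\E\Psi$ for its expectation after the $p^{-it}$ are replaced by independent random variables $X_p$, uniformly distributed on the unit circle. Every coefficient of $\Psi$ is bounded by $\E|\Psi|$, so termwise integration gives
\begin{equation}\label{eq:mv}
 |\E_T\Psi-\E\Psi|\leq T^{-1/2}\E|\Psi|\qquad\text{if $\Psi$ has length at most }T^{1/8}.
\end{equation}
We call $H$ a \emph{form} if it is a sum or integral, with nonnegative weights, of functions $|\sum_pc_pp^{-it}|^2$. The multinomial theorem and Minkowski's inequality give the first of the bounds
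\begin{equation}\label{eq:form}
 \E H^r\leq r!\,(\E H)^r,\qquad \PP_T(H>9r\,\E H)\leq e^{-r}\qquad(r=1,2,\dots).
\end{equation}
The second follows from \eqref{eq:mv} whenever $H^r$ has length at most $T^{1/8}$. Both remain true with $p^{-2it}$ in place of $p^{-it}$. Suprema over an interval $I$ are majorized by forms by means of
\begin{equation}\label{eq:sob}
 \sup_I|f|^2\leq\frac{2}{|I|}\int_I|f|^2+2|I|\int_I|f'|^2.
\end{equation}

\begin{proposition}\label{prod} For $1\leq j\leq N$, let $W_j\geq0$ be a function of $t$, and let $U_j,U_j'\geq0$ be polynomials of length at most $x_j$ with $U_j-U_j'\leq W_j\leq U_j$. Suppose that different $j$ involve disjoint sets of primes, that $\prod x_j\leq T^{1/8}$, and that $|\E U_j-\gamma_j|+\E U_j'\leq\eta_j\gamma_j$, where $\gamma_j>0$ and $\sum\eta_j\leq1$. Then
\begin{equation*}
 \E_T\prod_jW_j=\Big(1+O\Big(\sum_j\eta_j+T^{-1/2}\Big)\Big)\prod_j\gamma_j.
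\end{equation*}
\end{proposition}
\begin{proof} We have $0\leq\prod_jU_j-\prod_jW_j\leq\sum_jU_j'\prod_{l\neq j}U_l$. Apply \eqref{eq:mv} and independence.
\end{proof}

Let $\chi$ be the probability density proportional to $\exp(-1/(1-4x^2))$ on $(-1/2,1/2)$ and zero elsewhere. It satisfies the Gevrey bounds $|\chi^{(k)}|\leq C^{k+1}(k!)^2$. Such bounds are preserved under products and convolutions. For a function $f$ with bounded support they imply $\hat f(\xi)\ll\exp(-c|\xi|^{1/2})$. Put $\kappa=\chi*\chi/(\chi*\chi)(0)$. Then $\kappa$ is positive exactly on $(-1,1)$, and $\kappa=\hat\omega$ for an even probability density $\omega(v)\ll\exp(-c|v|^{1/2})$. Define
\begin{align*}
 P_\Delta(t)&=\Re e^{-i\theta}\sum_p\frac{\kappa(\log p/\Delta)}{p^{1/2+it}},&
 P^*_\Delta(t)&=\Re e^{-i\theta}\sum_p\frac{\kappa(2\log p/\Delta)}{2p^{1+2it}}.
\end{align*}

Two known formulas connect $\LL$ with the primes. The first is Selberg's convolution formula (see \cite[Lemma 5]{Ts}). Under RH, for $1\leq\Delta\leq\log T$ and $t\in[T/2,3T]$, it gives
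\begin{equation*}
 \int\LL(t+w/\Delta)\,\omega(w)\,dw=P_\Delta(t)+P^*_\Delta(t)+O(1).
\end{equation*}
Let $(\log T)^{\epsilon/2}\leq\Delta\leq\log T$ and $0\leq y\leq\log T$. Using $\LL(t)\leq C\log(|t|+2)$ in the range $|w|>\Delta/n$, we see that $M(t)\leq m-y$ implies
\begin{equation}\label{eq:conv}
 P_\Delta(t+v)+P_\Delta^*(t+v)\leq m-y+O(1)\qquad(|v|\leq h-1/n).
\end{equation}
The second is a one-sided bound. Under RH there is a function $g$ on $[0,1]$ with $g(s)=e^{-i\theta}+O(s)$ such that, for large $x\leq T^{1/2}$ and $t\in[T/2,3T]$,
\begin{equation}\label{eq:os}
 \LL(t)\leq\Re\sum_{p\leq x}\frac{g(\log p/\log x)}{p^{1/2+it}}+\Re\sum_{p\leq\sqrt x}\frac{e^{-i\theta}}{2p^{1+2it}}+C\frac{\log T}{\log x}.
\end{equation}
For $\theta=0$ this is \cite[Proposition]{So2}, and for $\theta=\pm\pi/2$ see \cite[Proposition 1]{I} or \cite[inequality (OS)]{Hu}. The general case is a nonnegative combination of these.

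\section{A harmonic measure}\label{harm}
The next proposition is the source of the exponent $\alpha$. Part (a) limits how far the small primes can lower $\LL$ on an interval, and part (b) shows that the limit is nearly attained.

\begin{proposition}\label{prop3} Let $u$ be sufficiently large.

\textup{(a)} There is an even probability density $\mu\ll\sqrt u$, supported in $|v|\leq h-1/u$, such that for $\xi>0$
\begin{equation*}
 \hat\mu(\xi)\ll\sqrt u\,e^{u/\alpha-\min(\xi,u)/2}\qquad\text{and}\qquad\hat\mu(\xi)\ll\sqrt u/\xi.
\end{equation*}

\textup{(b)} There are complex numbers $a_p$, vanishing for $\log p>u^4$, such that $|a_p|\leq1/4$, $\sum|a_p|^2\ll u^4e^u$, and
\begin{equation*}
 \Re e^{-i\theta}\sum_pa_pp^{-1/2-iv}\leq-u^{-3}e^{u/\alpha}\qquad(|v|\leq h).
\end{equation*}
\end{proposition}

\begin{proof} Let $h'=h-1/u$ in (a) and $h'=h+1/u$ in (b). Consider
\begin{equation*}
 G(v)=\frac1\pi\arcsin\Big(\frac{\cosh\pi v}{\cosh\pi h'}\Big),\qquad0<\Im v<1/2.
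\end{equation*}
The argument of the arcsine lies in the right half-plane and avoids $[1,\infty)$. Hence $G$ is analytic, extends continuously to the closed strip, and satisfies $0\leq\Re G\leq1/2$. We have $\Re G=0$ on $\Im v=1/2$, and $\Re G=1/2$ for real $v$ with $|v|\geq h'$. On $[-h',h']$ the function $G$ is real and even and increases with $|v|$. Moreover, $G(v)=G(0)+O(v^2)$ near $0$, and $uG(0)=u/\alpha+O(1)$. Put
\begin{equation*}
 f_\pm(v)=\exp\big(\pm u(G(v)-G(0))-v^2\big).
\end{equation*}
Moving the line of integration to $\Im v=1/2$, we obtain
\begin{equation}\label{eq:shift}
 \hat f_\pm(\xi)\ll e^{\mp u/\alpha-\xi/2}\qquad(\xi\in\mathbb R).
\end{equation}

For (a), let $\mu$ be the restriction of $f_-$ to $[-h',h']$, divided by its integral, which is $\gg u^{-1/2}$. On the rest of the real line $f_-(v)\ll e^{u/\alpha-u/2-v^2}$, so the first bound follows from \eqref{eq:shift}. The second holds because $\mu$ is unimodal.

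For (b), let $f=\Re f_+$ on the real line. Then $f\gg1$ on $[-h',h']$ and $f(v)\ll e^{u/2-u/\alpha-v^2}$ everywhere. Combine the latter with \eqref{eq:shift} and its analogue for $vf_+(v)$. It follows that
\begin{equation*}
 a(\xi)=-\pi^{-1}u^{-2}e^{u/\alpha}\hat f(\xi)\,\kappa(\xi/u^4)
\end{equation*}
satisfies $|a(\xi)|+|a'(\xi)|\ll u^{-2}e^{\min(\xi,u)/2}$ for $\xi\geq0$. By Fourier inversion, for $|v|\leq h$,
\begin{equation*}
 \Re\int_0^\infty a(\xi)e^{-i\xi v}d\xi=-u^{-2}e^{u/\alpha}\int f(v+w/u^4)\,\omega(w)\,dw\leq-cu^{-2}e^{u/\alpha},
\end{equation*}
since $\omega$ has mass $O(\exp(-cu^{3/2}))$ in $|w|>u^3$. Now set $a_p=e^{i\theta}a(\log p)\,p^{-1/2}\log p$. Then $a_p\ll u^{-2}\log p\,\min(1,(e^u/p)^{1/2})$, which gives both bounds for the $a_p$. Finally, partial summation and $\sum_{p\leq x}\log p=x+O(\sqrt x\log^22x)$ give
\begin{equation*}
 \sum_pa(\log p)\frac{\log p}{p^{1+iv}}=\int_0^\infty a(\xi)e^{-i\xi v}d\xi+O(u).\qedhere
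\end{equation*}
\end{proof}

\section{Gaussian approximation of blocks of primes}\label{blocks}
We divide the primes into disjoint blocks with smooth densities. Let $\Theta(\xi)=\int_\xi^\infty\chi(x-3/2)dx$, which is $1$ for $\xi\leq1$ and $0$ for $\xi\geq2$. Let $\psi(\xi)=\Theta(\xi)-\Theta(e\xi)$, so that $\int_0^\infty\psi(\xi)d\xi/\xi=1$. Put $2$ in $\mathcal P_0$, and for $k\geq1$ put the primes with $2e^{k-1}<\log p\leq e^k$ in $\mathcal P_k$. For $k\geq0$, go through the primes with $e^k<\log p\leq2e^k$ in increasing order. Put $p$ in $\mathcal P_k$ if the integer part of the running sum of $\Theta(e^{-k}\log p)$ increases at $p$, and in $\mathcal P_{k+1}$ otherwise.

For $k\geq1$, the number of $p\leq x$ in $\mathcal P_k$ is $\sum_{p\leq x}\psi(e^{-k}\log p)+O(1)$. Let $e^k\leq\Delta\leq\infty$ and $|v|\leq3h$. The prime number theorem under RH gives
\begin{multline}\label{eq:cov}
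 \sum_{p\in\mathcal P_k}\kappa\Big(\frac{\log p}{\Delta}\Big)^2\frac{\cos(v\log p)}p\\
 =\int_0^\infty\kappa\Big(\frac{e^k\xi}\Delta\Big)^2\psi(\xi)\cos(e^kv\xi)\frac{d\xi}\xi+O(e^{-ce^k})\ll e^{-c(e^k|v|)^{1/2}},
\end{multline}
where the last step uses the Gevrey bounds. With sharp cutoffs the decay would only be polynomial, which is not enough for Section~\ref{upper}.

For an interval $J$ and $L\geq1$, let $w_J^L$ be the convolution of $\mathbf 1_J$ with $L^{10}\chi(L^{10}x)$.

\begin{proposition}\label{prop4} There is an absolute constant $L_0\geq10$ with the following property. Let $L\geq L_0$ and $r\leq L$. For $\nu\leq r$, let $J_\nu\subset[-2L,2L]$ be an interval, and let $Y_\nu=\Re\sum_{p\in\mathcal P_k}c_{\nu,p}p^{-it}$, where
\begin{equation*}
 |c_{\nu,p}|\leq e^{-L^6},\qquad|\E Y_\nu Y_{\nu'}-\tfrac12\mathbf 1_{\nu=\nu'}|\leq e^{-L^6}.
\end{equation*}
Put $W(x)=\prod_\nu w^L_{J_\nu}(x_\nu)$. Then there are polynomials $U,U'\geq0$ in the primes of $\mathcal P_k$, of length at most $\exp(2e^kL^{61})$, such that $U-U'\leq W(Y)\leq U$ and
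\begin{equation*}
 |\E U-\E W(\NN_1,\dots,\NN_r)|+\E U'\leq e^{-L^5}.
\end{equation*}
\end{proposition}

\begin{proof} Write $W$ as a Fourier integral. We have $\int|\hat W|\leq e^{L^2}$, and the part outside the cube $\max|\xi_\nu|\leq L^{25}$ is at most $e^{-L^7}$. Let $d\in[L^{60},L^{61}]$ be an even integer. Inside the cube, replace the exponential by its Taylor polynomial of degree $d-1$. This gives a real polynomial $\Pi$ on $\mathbb R^r$ with
\begin{equation*}
 |W(x)-\Pi(x)|\leq E(x):=e^{-L^7}+e^{L^2}(L^{26}|x|)^d/d!.
\end{equation*}
Take $U=\Pi(Y)+E(Y)$ and $U'=2E(Y)$. By \eqref{eq:form}, $\E|Y|^d\leq(rd)^{d/2}$, so $\E U'\leq4e^{-L^7}$.

It remains to compare $\E W(Y)$ with $\E W(\NN)$. For $\xi$ in the cube put $z_p=|\sum_\nu\xi_\nu c_{\nu,p}|$. Then $z_p\leq L^{26}e^{-L^6}$ and $\sum z_p^2=2\E(\xi\cdot Y)^2=|\xi|^2+O(L^{52}e^{-L^6})$. As in \cite[Section 3]{W}, the characteristic function is a product of Bessel functions,
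\begin{equation*}
 \E e^{i\xi\cdot Y}=\prod_pJ_0(z_p)=e^{-|\xi|^2/4}+O(L^{110}e^{-L^6}).
\end{equation*}
Integration against $\hat W$ gives the claim.
\end{proof}

\section{The upper bound}\label{upper}
In this section we define $u$ and $K$ by
\begin{equation*}
 y=u^2e^{u/\alpha},\qquad K=\lceil e^u\rceil\asymp y^\alpha(\log y)^{-2\alpha}.
\end{equation*}
Note that $y^2\leq K\leq(\log T)^{1-\epsilon}$ and $u\leq n$. If $y>2n$, let $\Delta=(\log T)^{\epsilon/2}$. If $y\leq2n$, let
\begin{equation*}
 k_0=\lceil50u\rceil,\qquad N=\lfloor n-62u\rfloor-k_0,\qquad\Delta=e^{k_0+N}.
\end{equation*}
In the latter case we write $P_\Delta(t+v)=F_1(v)+F_2(v)+F_3(v)$, according as $p\in\mathcal P_k$ with $k\leq10u$, with $10u<k\leq k_0$, or with $k_0<k\leq k_0+N$. The next proposition says that the large primes produce high points even in very short intervals, with very few exceptions.

\begin{proposition}\label{prop5} Let $y\leq2n$. There is a constant $C$ such that, for every interval $I\subset[-h,h]$ of length $K^{-25}$,
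\begin{equation*}
 \PP_T\Big(\sup_IF_3<m-Cu\Big)\leq e^{-K}.
\end{equation*}
\end{proposition}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thma}]
We discard sets of $t$ of total probability $O(K^{25}e^{-K})$ and show that $M(t)\leq m-y$ is impossible for the remaining $t$. In both cases $\Delta K\leq(\log T)/8$, so \eqref{eq:form} applies with $r=K$.

The primes $p\leq K$ contribute $O(\log u)$ to $P^*_\Delta$. For the others we use \eqref{eq:sob}, \eqref{eq:form}, and $\sum_{p>K}(\log p)^2/p^2\ll u/K$. We may thus assume that $P^*_\Delta(t+v)\ll u$ for $|v|\leq h$. By \eqref{eq:conv}, $M(t)\leq m-y$ then implies
\begin{equation}\label{eq:low}
 P_\Delta(t+v)\leq m-3y/4\qquad(|v|\leq h-1/u).
\end{equation}

Let $\mu$ be as in Proposition~\ref{prop3}(a). Using its second bound for $\log p>e^u$ and its first bound otherwise, we find
\begin{equation*}
 \sum_{p\leq e^u}\frac{|\hat\mu(\log p)|}{\sqrt p}\ll ue^{u/\alpha},\qquad\sum_{p>e^u}\frac{|\hat\mu(\log p)|^2}p\ll u^2e^{2u/\alpha-u}.
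\end{equation*}
Let $F(v)=P_\Delta(t+v)$ if $y>2n$, and $F=F_1$ if $y\leq2n$. Bound the primes $p\leq e^u$ trivially and apply \eqref{eq:form} to the others. We may then assume that
\begin{equation}\label{eq:test}
 \Big|\int F(v)\mu(v)\,dv\Big|\leq Cue^{u/\alpha}\leq y/8.
\end{equation}
If $y>2n$, then $m-3y/4<-y/4$, and \eqref{eq:test} contradicts \eqref{eq:low}.

Let $y\leq2n$, so that $K\leq n^{O(1)}$. By \eqref{eq:form} we may assume that, in $L^2[-h,h]$,
\begin{equation}\label{eq:norms}
 \|F_1\|^2\ll Ku,\qquad\|F_1'\|^2\ll K^{21},\qquad\|F_2'\|^2\ll K^{101}.
\end{equation}
Let $\Gamma$ be the set of $|v|\leq h-1/u$ with $F_1(v)\geq-y/4$. By \eqref{eq:test} and the Cauchy-Schwarz inequality,
\begin{equation*}
 y/8\leq\int_\Gamma(F_1+y/4)\,\mu\ll u\sqrt K\,|\Gamma|^{1/2},
\end{equation*}
so $|\Gamma|\geq1/K$. Hence there are $K$ intervals of length $2K^{-25}$ in $|v|\leq h-1/u$, with centres in $\Gamma$ and mutual distances at least $K^{-3}$. By \eqref{eq:norms}, $F_1\geq-y/4-1$ on all of them.

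Suppose that each of these intervals contains a point where $F_2<-y/8-1$. By \eqref{eq:norms}, there are then points $v_1,\dots,v_K\in[-h,h]\cap K^{-110}\mathbb Z$, with mutual distances at least $K^{-3}/2$, such that $\sum_sF_2(v_s)<-Ky/8$. For fixed points of this kind, \eqref{eq:cov} shows that $(\sum_sF_2(v_s))^2$ is majorized by a form of expectation $O(Ku)$. Its moment of order $\lceil Ky\rceil$ bounds the probability by $(Cu/y)^{Ky}\leq e^{-Ky}$. There are only $e^{O(Ku)}$ choices of the points, so we may discard this case.

Therefore $F_1+F_2\geq-y/2$ throughout one of our intervals. That interval contains one of the $O(K^{25})$ intervals $K^{-25}[j,j+1]\subset[-h,h]$, $j\in\mathbb Z$. By Proposition~\ref{prop5}, we may assume that $F_3$ reaches $m-Cu$ on each of these. This contradicts \eqref{eq:low}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop5}]
Write $F_3=\sum_{j=1}^N\sigma_jY_j$, where $\sigma_jY_j$ is the contribution of $\mathcal P_{k_0+j}$ and
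\begin{equation*}
 \sigma_j^2=\int_0^\infty\kappa(e^{j-N}\xi)^2\psi(\xi)\frac{d\xi}\xi.
\end{equation*}
We have $\sigma_j\gg1$ and $\sigma_j=1+O(e^{j-N})$. Let $L_j=2K+\ell_j$, and call $v,v'$ \emph{separated at level $j$} if $|v-v'|\geq L_j^{13}e^{-k_0-j}$. By \eqref{eq:cov}, Proposition~\ref{prop4} applies with $L=L_j$ to the values of $Y_j$ at up to $2K$ points which are pairwise separated at level $j$.

For each $j$, partition $\mathbb R$ into intervals $J$ of length $L_j^{-10}$, so that $\sum_Jw_J^{L_j}=1$. Let $\mathcal A\subset\mathbb R^N$ be the set in Proposition~\ref{propA}. For $0\leq q\leq N$ put
\begin{equation*}
 W_q(x)=\sum_{(J_j)_{j>q}}\ \prod_{j>q}w^{L_j}_{J_j}(x_j),\qquad\gamma_q=\E W_q(\NN),
\end{equation*}
where the sum is over the tuples for which the product does not vanish identically on $\mathcal A$. Then $\mathbf 1_{\mathcal A}\leq W_0\leq W_q\leq1$. Moreover, $W_q(x)>0$ implies $\sum_{j>q}|x_j-x_j'|\leq1$ for some $x'\in\mathcal A$. By Proposition~\ref{propA}(b) and (c),
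\begin{equation}\label{eq:gam}
 1\leq\gamma_q/\gamma_0\ll\exp(q-\ell_q^{1/10}).
\end{equation}
If $W_0(Y(v))>0$, then
\begin{equation}\label{eq:high}
 F_3(v)\geq\lambda N-1-O\Big(\sum_je^{j-N}\ell_j\Big)\geq m-Cu.
\end{equation}

Choose subintervals $I_1,\dots,I_K$ of $I$ of length $\rho=K^{-26}/2$ and with mutual distances at least $\rho$. Since $\rho e^{k_0}\gg K^{24}$, points of different subintervals are separated at every level. Let $q(v,v')$ be the last level at which $v,v'$ are not separated, or $0$ if there is none. Define
\begin{align*}
 Z_s&=\frac1{\gamma_0\rho}\int_{I_s}W_0(Y(v))\,dv,\\
 Z_s'&=\frac1{(\gamma_0\rho)^2}\int_{I_s}\int_{I_s}W_0(Y(v))\,W_{q(v,v')}(Y(v'))\,dv\,dv'.
\end{align*}
Then $Z_s'\geq Z_s^2$, so $1-2Z_s+Z_s'\geq(1-Z_s)^2$. By \eqref{eq:high}, all $Z_s$ vanish on the event in the proposition. Its probability is therefore at most
\begin{equation}\label{eq:many}
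 \E_T\prod_{s=1}^K(1-2Z_s+Z_s').
\end{equation}

Multiply out and insert the definition of $W_q$. Each integrand becomes a sum of products over $j$. The $j$th factor involves $Y_j$ at no more than $2K$ points, and by the choice of $q(v,v')$ these are separated at level $j$. The Gaussian expectation of this factor is at least $\exp(-CL_j^3)$, and
\begin{equation*}
 \sum_je^{k_0+j}L_j^{61}\ll\Delta K^{61}\ll(\log T)/K.
\end{equation*}
Hence Propositions~\ref{prop4} and~\ref{prod} apply with $\eta_j=\exp(-L_j^4)$. For disjoint sets $A,B\subset\{1,\dots,K\}$ we obtain
\begin{equation*}
 \E_T\prod_{s\in A}Z_s\prod_{s\in B}Z_s'=(1+O(e^{-K^2}))\,\beta^{|B|},\qquad\beta=\frac1{\rho^2}\int_0^\rho\!\!\int_0^\rho\frac{\gamma_{q(v,v')}}{\gamma_0}\,dv\,dv'.
\end{equation*}
By \eqref{eq:gam},
\begin{equation*}
 0\leq\beta-1\ll\sum_{q=1}^N\frac{L_q^{13}e^{-k_0-q}}\rho\exp(q-\ell_q^{1/10})\ll\frac{K^{13}}{\rho e^{k_0}}\ll K^{-11}.
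\end{equation*}
Thus \eqref{eq:many} equals $(\beta-1)^K+O(5^Ke^{-K^2})$, which is at most $e^{-K}$.
\end{proof}

\section{The lower bound}\label{lower}
We now choose the parameters afresh. Let
\begin{equation*}
 y=u^{-4}e^{u/\alpha},\quad k_0=\lceil4\log u\rceil,\quad N=\lfloor n-C_0\rfloor-k_0,\quad\tau_j=n-k_0-j,
\end{equation*}
where $C_0$ is a large constant. Then $e^u\asymp y^\alpha(\log y)^{4\alpha}$, so $e^u\leq(\log T)^{1-\epsilon/2}$. Let $\mathcal B_0=\bigcup_{k\leq k_0}\mathcal P_k$ and $\mathcal B_j=\mathcal P_{k_0+j}$ for $1\leq j\leq N$. For $0\leq l\leq j\leq N$ define
\begin{equation*}
 Y_l(v)=\Re e^{-i\theta}\sum_{p\in\mathcal B_l}\frac1{p^{1/2+i(t+v)}},\qquad D_{l,j}(v)=\sum_{p\in\mathcal B_l}\frac{d_{p,j}}{p^{1/2+i(t+v)}}.
\end{equation*}
Here $d_{p,j}=g(e^{-k_0-j}\log p)-e^{-i\theta}\ll e^{l-j}$, with $g(s)=0$ for $s>1$. We apply \eqref{eq:os} with $\log x=e^{k_0+j}$, and complete the sum over prime squares by Mertens' formula. For $|v|\leq h$ and $\tau_j\leq n/4$, this gives
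\begin{equation}\label{eq:maj}
 \LL(t+v)\leq\sum_{l=0}^j\Big(Y_l(v)+|D_{l,j}(v)|+\Big|\sum_{p\in\mathcal B_l}\frac1{p^{1+2i(t+v)}}\Big|\Big)+C_1e^{\tau_j},
\end{equation}
with $C_1$ independent of $C_0$. We need an upper bound for the contribution of the large primes which survives a change of measure on the small ones.

\begin{proposition}\label{prop6} Let $\QQ$ be a probability measure on $[T,2T]$ such that
\begin{equation}\label{eq:Q}
 \E_\QQ\Psi\leq2\,\E\Psi
\end{equation}
for all polynomials $\Psi\geq0$ of length at most $T^{1/10}$ which involve no prime of $\mathcal B_0$. Then, with $\QQ$-probability at least $3/4$, for every $|v|\leq h$ there is a $j\leq N$ with $\tau_j\leq n/4$ and
\begin{equation}\label{eq:goal}
 \sum_{l=1}^j\big(Y_l(v)+|D_{l,j}(v)|\big)+C_1e^{\tau_j}\leq m+2u.
\end{equation}
\end{proposition}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thma}]
Let $a_p$ be as in Proposition~\ref{prop3}(b). These numbers vanish outside $\mathcal B_0$. Choose $r_p$ with $\overline{r_p}/(1+|r_p|^2)=a_p$ and $|r_p|\leq2|a_p|$. Put
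\begin{equation*}
 V=\sum_p|r_p|^2\ll u^4e^u,\qquad R_\infty=\prod_p\frac{1+r_pp^{-it}}{(1+|r_p|^2)^{1/2}}.
\end{equation*}
In the random model, $|R_\infty|^2$ is a probability density under which the $X_p$ are independent with expectations $a_p$. Let $R$ be the sum of the terms of $R_\infty$ with at most $d=\lceil u^5e^u\rceil$ prime factors. Then $R$ has length at most $\exp(u^4d)=T^{o(1)}$, and
\begin{equation*}
 \E|R-R_\infty|^2\leq\sum_{j>d}\frac{V^j}{j!}\leq e^{-d},\qquad\E|R|^4\leq\prod_p(1+4|r_p|^2+|r_p|^4)\leq e^{5V}.
\end{equation*}
Let $\QQ$ have density $|R|^2/\E_T|R|^2$ with respect to $\PP_T$. By \eqref{eq:mv} and independence it satisfies \eqref{eq:Q}. By \eqref{eq:mv} and the Cauchy-Schwarz inequality, $\PP_T(A)\gg e^{-5V}\QQ(A)^2$ for every event $A$. Since $V\ll y^\alpha(\log y)^{4\alpha+4}$, it suffices to show that $\QQ(M\leq m-y)\geq1/2$.

The set $\mathcal B_0$ has $\exp(O(u^4))$ elements. Replacing $R$ by $R_\infty$ and bounding the sum below trivially in the error term, we therefore obtain, for all complex $c_p$,
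\begin{equation}\label{eq:var}
 \E_\QQ\Big|\sum_{p\in\mathcal B_0}c_p(p^{-it}-a_p)\Big|^2\ll\sum_p|c_p|^2.
\end{equation}
We claim that with $\QQ$-probability at least $3/4$, for all $|v|\leq h$ and all $j$ with $\tau_j\leq n/4$,
\begin{equation*}
 Y_0(v)\leq-uy+O(u^4),\quad D_{0,j}(v)\ll1,\quad\sum_{l=0}^N\Big|\sum_{p\in\mathcal B_l}\frac1{p^{1+2i(t+v)}}\Big|\ll k_0.
\end{equation*}
The first bound follows from Proposition~\ref{prop3}(b), \eqref{eq:var}, \eqref{eq:sob}, and Markov's inequality. The second follows in the same way, since $d_{p,j}\ll e^{-j}$, the sum of $e^{-j}$ over these $j$ is $O(u^4(\log T)^{-3/4})$, and $\sum|a_p|p^{-1/2}\ll u^3e^{u/2}\ll(\log T)^{1/2}$. In the third, the term $l=0$ is trivially $O(k_0)$. By \eqref{eq:sob} and \eqref{eq:Q}, the suprema of the other terms have total expectation $O(1)$.

Combining this with \eqref{eq:maj} and Proposition~\ref{prop6}, we get $M(t)\leq m-uy+O(u^4)\leq m-y$ with $\QQ$-probability at least $1/2$.
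\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop6}]
Let $L_j=L_0+\ell_j$. For $1\leq j\leq N$, bisect $[-h,h]$ repeatedly until the pieces first have length at most $e^{-k_0-j}L_j^{-3}$, and call them the cells of level $j$. These partitions are nested, and there are $O(e^{k_0+j}\ell_j^3)$ cells of level $j$. For such a cell $I$, apply \eqref{eq:sob} on an interval of length $e^{-k_0-j}$ containing $I$. This gives a form $H_I$ in the primes of $\mathcal B_j$ with $\E H_I\ll1$ and
\begin{equation*}
 H_I\geq\sup_I\Big(Y_j^2+e^{-2(k_0+j)}(Y_j')^2+\sum_{l=j}^Ne^{3(l-j)/2}|D_{j,l}|^2\Big).
\end{equation*}
Call $I$ \emph{wild} if $H_I>e^{4\tau_j/3}$. If none of the cells of level at most $j$ containing $v$ is wild, then
\begin{equation}\label{eq:z}
 \sum_{l=1}^j|D_{l,j}(v)|+C_1e^{\tau_j}\leq\sum_{l=1}^je^{-3(j-l)/4+2\tau_l/3}+C_1e^{\tau_j}\leq z_j:=C_2e^{\tau_j},
\end{equation}
with $C_2$ independent of $C_0$. Let $r=\lceil e^{\tau_j}/100\rceil$. The event that $I$ is wild is majorized by the polynomial $(e^{-4\tau_j/3}H_I)^r$, of length at most $T^{1/20}$. By \eqref{eq:form}, if $C_0$ is large, its expectation is at most
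\begin{equation}\label{eq:wild}
 \exp(-\tau_je^{\tau_j}/400)\leq e^{-3z_{j-1}}.
\end{equation}

Next we give each cell $I$ of level $j$ which is not wild a label $\xi_I\geq\sup_IY_j$. Write $[x]_j=L_j^{-2}(\lceil L_j^2x\rceil+1)$, and let $v_I$ be the centre of $I$. Put $\xi_I=[Y_j(v_I)]_j$ if $H_I\leq(\log L_j)^2$, and $\xi_I=\lceil\sqrt{H_I}\rceil$ otherwise.

A label $x$ of the first kind takes $O(L_j^2\log L_j)$ values, all with $|x|\leq\log L_j+1$. It confines $Y_j(v_I)$ to an interval. We enlarge this interval by $L_j^{-10}$ on each side and apply Proposition~\ref{prop4} with $r=1$, as \eqref{eq:cov} permits. A label $x$ of the second kind is an integer with $\log L_j<x\leq e^{2\tau_j/3}+1$. Its occurrence is majorized by $(H_I/(x-1)^2)^x$, which has expectation at most $(C/x)^x$. Thus each event $\xi_I=x$ is majorized by a polynomial $U_{I,x}\geq0$ in the primes of $\mathcal B_j$ such that
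\begin{equation}\label{eq:lab}
 \E U_{I,x}\leq\PP([\NN_j]_j=x)+\eta_j(x),\qquad\sum_xe^{3|x|}\eta_j(x)\ll L_j^{-2},
\end{equation}
with $\eta_j(x)\geq0$. If $C_0$ is large, a product of one such polynomial for each level has length at most $T^{1/20}$, because
\begin{equation*}
 \sum_j2e^{n-\tau_j}\big(L_j^{61}+e^{2\tau_j/3}+1\big)\leq e^n/20.
\end{equation*}

Let $b_j=u+5\log\ell_j$. For a chain of cells $I_1\supset\dots\supset I_j=I$, put $s_l=\xi_{I_1}+\dots+\xi_{I_l}-\lambda l$. For $z\geq0$, let $E(I,z)$ be the event that no cell of the chain is wild, that $s_l\leq b_l$ for $l<j$, and that $s_j\geq b_j-z$. It is majorized by the sum of $\prod_lU_{I_l,x_l}$ over the admissible sequences of labels. We claim that this polynomial has expectation
\begin{equation}\label{eq:chain}
 \ll e^{-j-b_j+3z}.
\end{equation}
Indeed, insert \eqref{eq:lab} and multiply out. Fix the set $B$ of levels at which $\eta_l$ is chosen, and the labels $x_l$ for $l\in B$. The sum over the other labels is the probability of an event for the $\NN_l$, $l\notin B$. At the cost of a factor $C^{|B|}$ we may also require $\NN_l\in[0,1]$ for $l\in B$. Then the walk $\NN_1+\dots+\NN_l-\lambda l$ differs from $s_l$ by at most $z'=1+\sum_{l\in B}(|x_l|+1)$. Apply Proposition~\ref{propA}(a) with $z+z'$ in place of $z$. Summing over $B$ and the $x_l$ produces the factor $\prod_l(1+O(L_l^{-2}))\ll1$. This proves \eqref{eq:chain}.

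We now exclude three events:

(i) some cell of a level $j$ with $\tau_j\geq n/4-1$ is wild;

(ii) $E(I,0)$ holds for some cell $I$;

(iii) $E(I,z_j)$ holds for some cell $I$ of level $j<N$ which contains a wild cell of level $j+1$.

\noindent By \eqref{eq:Q} and \eqref{eq:wild}, event (i) has $\QQ$-probability $o(1)$. By \eqref{eq:Q}, \eqref{eq:wild}, \eqref{eq:chain}, and the independence of different blocks under $\E$, events (ii) and (iii) have $\QQ$-probability
\begin{equation*}
 \ll\sum_je^{k_0+j}\ell_j^3\,e^{-j-b_j}\ll e^{k_0-u}.
\end{equation*}
So the excluded events have total probability at most $1/4$.

Suppose that none of them occurs. Given $v$, let $j\leq N$ be maximal such that the first $j$ cells containing $v$ are not wild. By (i), $\tau_j\leq n/4$. By (ii), $s_l<b_l$ for all $l\leq j$. If $j<N$, then $s_j+z_j<b_j$ by (iii), while $z_N\ll1$. By \eqref{eq:z}, the left hand side of \eqref{eq:goal} is therefore at most
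\begin{equation*}
 \lambda j+s_j+z_j\leq\lambda j+b_j+O(1)\leq\lambda N+u+O(1)\leq m+2u.\qedhere
\end{equation*}
\end{proof}

\section{Proof of Corollaries~\ref{cor1}, \ref{cor2}, and~\ref{cor3}}
\begin{proof}[Proof of Corollaries~\ref{cor1} and~\ref{cor2}]
Along the given sequence,
\begin{equation*}
 \limsup\PP_T(M\leq m-y)\leq F(-y)\leq\liminf\PP_T(M\leq m-y+1),
\end{equation*}
which gives Corollary~\ref{cor1}. For Corollary~\ref{cor2} take $h=H/2$ and $y=m$. For $\theta=0$, $\pi/2$, and $-\pi/2$, the event $M(t)\leq0$ says that $|\zeta|\leq1$, $S\leq0$, and $S\geq0$, respectively, on $[t-h,t+h]$. Translating $t$ by $h$ changes its probability by $O(1/T)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
The first inequality follows from the lower bound in Theorem~\ref{thma} with $y=(\log T)^{(1-\epsilon)/\alpha}$. For the second, take $u=2n$, and let $f_-$ and $\mu$ be as in the proof of Proposition~\ref{prop3}(a). In
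\begin{equation*}
 \int_{-T/2}^{T/2}\log\zeta(1/2+it+iv)\,\overline{f_-(\bar v)}\,dv
\end{equation*}
we move the path to $\Im v=-1/2$, as RH permits. There $\log\zeta\ll n$, and the short sides are negligible, so the integral is $O(ne^{u/\alpha})$. The integral of $|\log\zeta|$ over a unit interval of the critical line at this height is $O(\log T)$. Hence the part of the original path outside the support of $\mu$ contributes $O(e^{u/\alpha-u/2}\log T)=O(e^{u/\alpha})$. We conclude that
\begin{equation*}
 M(t)\geq\int\LL(t+v)\mu(v)\,dv\geq-Cn^{3/2}(\log T)^{2/\alpha}.\qedhere
\end{equation*}
\end{proof}

\begin{appendix}
\section{Random walk estimates}
This appendix derives the barrier estimates used above from the ballot theorem. They are of the type introduced in \cite{B}. Let $\Sigma_j=\NN_1+\dots+\NN_j$. For $a,b\geq0$ and $k\geq0$, we have (see, e.g., \cite[Lemma 2.1]{BDZ})
\begin{equation}\label{eq:bal}
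 \PP\Big(\max_{j\leq k}\Sigma_j\leq a,\ \Sigma_k\geq a-b\Big)\ll\frac{(1+a)(1+b)^2}{(k+1)^{3/2}}.
\end{equation}
For $a=b=1$ the reverse bound also holds, by the reflection principle for Brownian motion. Put $S_j=\Sigma_j-\lambda j$. For a constant $B$, let $\mathcal A$ be the set of $x\in\mathbb R^N$ such that $\sum_{l\leq N}(x_l-\lambda)\geq0$ and
\begin{equation*}
 |x_j|\leq\ell_j+B,\qquad\sum_{l\leq j}(x_l-\lambda)\leq B-\ell_j^{1/10}\qquad(1\leq j\leq N).
\end{equation*}

\begin{proposition}\label{propA} There is an absolute constant $B$ such that the following holds for large $N$.

\textup{(a)} If $a,z\geq0$, $b_j=a+5\log\ell_j$, and $1\leq k\leq N$, then
\begin{equation*}
 \PP(S_j\leq b_j+z\text{ for }j<k,\ S_k\geq b_k-z)\ll e^{-k-b_k+3z}.
\end{equation*}

\textup{(b)} $\PP((\NN_1,\dots,\NN_N)\in\mathcal A)\gg e^{-N}$.

\textup{(c)} For $1\leq q\leq N$, the probability that $\sum_{j>q}|\NN_j-x_j|\leq1$ for some $x\in\mathcal A$ is $O(\exp(q-N-\ell_q^{1/10}))$.
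\end{proposition}

\begin{proof} Let $\tilde\PP$ be the measure under which $(S_j)$ has the law of $(\Sigma_j)$. For an event $E$ depending on the first $k\leq N$ steps,
\begin{equation}\label{eq:tilt}
 \PP(E)=e^{-\lambda^2k}\,\tilde\E\big[e^{-2\lambda S_k}\mathbf 1_E\big].
\end{equation}
Here $3/2\leq2\lambda\leq2$ and $e^{-\lambda^2k}\asymp e^{-k}N^{3k/(2N)}\ll e^{-k}(k+1)^{3/2}$.

(a) Restrict to $S_k-b_k+z\in[\nu,\nu+1)$ with an integer $\nu\geq0$. Suppose that the maximum of $S_0,\dots,S_k$ is attained at time $j$ and lies in $[r,r+1)$, $r\geq0$ an integer. Since $\ell_j\leq\ell_k+\min(j,k-j)$, we have
\begin{equation*}
 r\leq b_k+z+\nu+1+5\log(1+\min(j,k-j)).
\end{equation*}
Applying \eqref{eq:bal} before and after time $j$ bounds the $\tilde\PP$-probability by a constant times $(1+r+z)^3(j+1)^{-3/2}(k-j+1)^{-3/2}$. The sum over $r$ and $j$ is $O((1+b_k+z+\nu)^4k^{-3/2})$. Now use \eqref{eq:tilt} and sum over $\nu$.

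(b) The event $E=\{\max_{j\leq N}S_j\leq1,\ S_N\geq0\}$ has $\tilde\PP(E)\gg N^{-3/2}$. Applying \eqref{eq:bal} before and after time $j$ gives
\begin{equation*}
 \tilde\PP(E,\ S_j>-\ell_j^{1/10})\ll\ell_j^{-6/5}N^{-3/2}.
\end{equation*}
On $E$, the bound $S_j\leq B-\ell_j^{1/10}$ can fail only if $\ell_j>(B-1)^{10}$. Furthermore, applying \eqref{eq:bal} to the walk without its $j$th step gives $\tilde\PP(E\mid\NN_j=x)\ll(1+|x|)^3N^{-3/2}$. Summing over $j$, we see that for large $B$ the conditions defining $\mathcal A$ fail on at most half of $E$. Now use \eqref{eq:tilt}.

(c) On this event, the walk $(S_{q+j}-S_q)_{j\leq N-q}$ ends at a point $z\geq\ell_q^{1/10}-B-1$ and never exceeds $z+B+1$. By \eqref{eq:bal} and \eqref{eq:tilt}, each unit interval of values $z$ contributes $O((1+|z|)e^{q-N-2\lambda z})$. Summing over these intervals gives the claim.
\end{proof}
\end{appendix}

\end{document}
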